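\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Sd}{\mathbb S^{d-1}}
\newcommand{\hd}{\mathcal H^{d-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

\title[A decomposition of $GBD$]{Functions of generalised bounded deformation\\ have bounded deformation\\ up to a piecewise rigid motion}
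\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, a function $u\in GBD(\Omega)$ is the sum of a function $v\in BD(\Omega)$ and a piecewise rigid motion, with linear estimates on $Ev$ and on the perimeter of the pieces. The matrix-valued measure associated to $u$ by Dal Maso and Donati coincides with $Ev$ outside a set of finite $\hd$ measure. It follows that $GBD$ functions are approximately differentiable almost everywhere and that the polar of their Cantor part is a symmetric tensor product. The partition depends only on the set of large jumps of $u$. The same construction gives the piecewise Korn inequality in $GSBD^p(\Omega)$, with no loss of exponent, for every $d\ge2$ and $1<p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\Rd$, $d\ge2$, be a bounded open set. The space $GBD(\Omega)$ of \emph{functions of generalised bounded deformation} and its subspace $GSBD(\Omega)$, due to Dal Maso \cite{DM}, are used to study fracture in linearised elasticity when no bound on the displacement is available. They are defined through one-dimensional slices, and their elements need not be locally integrable. Two classes of examples are immediate:
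\begin{enumerate}
\item[(a)] the space $BD(\Omega)$ of integrable functions $v$ whose symmetric gradient $Ev$ is a bounded measure (see \cite{ACDM,Temam});
\item[(b)] the space $PR(\Omega)$ of \emph{piecewise rigid motions} $\sum_ja_j\chi_{P_j}$, where $(P_j)_j$ is a partition of $\Omega$ with finite total perimeter and each $a_j$ is affine with skew-symmetric gradient.
\end{enumerate}

A general $u\in GBD(\Omega)$ has no distributional symmetric gradient. Dal Maso and Donati \cite{DMD} found a substitute for it. Let $J^r_u$ be the set where $u$ has a jump of amplitude at least $r>0$. Their main theorem provides a bounded measure $\mu_{u,r}$, with values in the symmetric matrices, such that
\begin{equation}\label{eq:mu}
\mu_{u,r}(B)\xi\cdot\xi=\int_{\Pi^\xi}Du^\xi_y\big((B\setminus J^r_u)^\xi_y\big)\dd\hd(y)
\end{equation}
for all $\xi\in\Sd$ and all Borel sets $B\subset\Omega$ (the notation is recalled in Section~\ref{sec:prel}). This measure has an absolutely continuous part, a jump part, and a Cantor part $\mu^c_u$. Their construction does not show that $\mu_{u,r}$ satisfies any differential constraint, and such constraints lie behind the deeper properties of $BD$ functions. In particular, \cite{DMD} records as open the question whether all $GBD$ functions are approximately differentiable.

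We prove that sums of the examples (a) and (b) exhaust $GBD(\Omega)$ (see Theorem~\ref{thm:structure}). If $\hd(\partial\Omega)<\infty$, then for every $u\in GBD(\Omega)$ and $r>0$ we can write
\begin{gather}
u=v+\sum_ja_j\chi_{P_j},\qquad v\in BD(\Omega),\label{eq:dec}\\
|Ev|(\Omega)\le C|\mu_{u,r}|(\Omega),\qquad
\sum_j\hd(\partial^*P_j)\le C\big(\hd(J^r_u)+\hd(\partial\Omega)\big),\label{eq:est}
\end{gather}
with $C$ depending only on $d$. Moreover, $\mu_{u,r}=Ev$ outside $J^r_u\cup\bigcup_j\partial^*P_j$. This contains the existence of $\mu_{u,r}$ and answers the question on approximate differentiability in the affirmative. It also extends to $\mu^c_u$ the theorem of De Philippis and Rindler \cite{DPR} on the polar of singular strains (see Corollary~\ref{cor:fine}).

The partition depends on $u$ only through the ``crack'' $J^r_u$, and \eqref{eq:est} is the case $p=1$ of a family of inequalities (see Theorem~\ref{thm:main}). To every set $J\subset\Omega$ of finite $\hd$ measure we associate a single partition, of total perimeter at most $C(\hd(J)+\hd(\partial\Omega))$, such that
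\begin{equation}\label{eq:korn}
\sum_j\min_{A=-A^T}\int_{P_j}|\nabla u-A|^p\dd x\le C_p\int_\Omega|\E u|^p\dd x
\end{equation}
for all $1<p<\infty$ and all $u\in GSBD^p(\Omega)$ with $J_u\subset J$. If the partition is allowed to depend on $u$, the part of its interfaces lying outside the crack can be made arbitrarily small, at the price of a larger constant (see Theorem~\ref{thm:sharp}). In this refinement, for $p>1$, we bound $v$ in $L^\infty$ but $\nabla v$ only in $L^1$. For $p=1$ we do not obtain an $L^\infty$ bound on $v$.

The closest earlier result is the \emph{piecewise Korn inequality} of Friedrich \cite{F}. It concerns $GSBD^2(\Omega)$ for $d=2$ and bounds the left-hand side of \eqref{eq:korn} with an exponent smaller than $2$. The critical exponent and the case $d\ge3$ are left open there. The version with small additional interfaces was obtained, again in the plane, by Friedrich and Solombrino \cite{FS}; its absence for $d\ge3$ is the reason for the restriction to $d=2$ in part of \cite{FPS}. In arbitrary dimension, the case $\E u=0$ is treated in \cite{CGP}, and functions with a small jump set in \cite{CCF,CCS}. The paper \cite{CCS} also proves approximate differentiability in $GSBD^p(\Omega)$ for $p>1$. Piecewise rigid motions are subtracted from sequences in $GBD(\Omega)$ in the compactness theorem of \cite{CC}, which gives convergence almost everywhere but no bound in $BD(\Omega)$. To our knowledge, \eqref{eq:dec} is new also for $d=2$.

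Let us outline the proof. We examine $J$ in each dyadic cube by means of straight lines. A count of intersections shows that only few cubes are crossed by many lines that meet $J$ in two distant points. In every other cube, either the segments avoiding $J$ hold the cube together, or $J$ acts on lines like a hyperplane. Such a cube has one or two \emph{phases}, on each of which $u$ is close to a rigid motion. This step adapts the idea, used by Cheeger, Kleiner, and Naor \cite{CKN}, of summing over all scales the failure of a set to be monotone along lines. A stopping-time construction in the manner of David and Semmes \cite{DS} then produces the partition.

The main difficulty for $p=1$ is that the same elastic energy must not be used at unboundedly many scales. In cubes with two phases we use only segments whose distance from $J$, measured along their own line, is comparable to the side of the cube. In the other cubes we discard the lines passing through points that have already been used too often. For $p>1$ we combine \cite{CCS} with a sparse domination argument, as in \cite{Lerner}.

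Section~\ref{sec:prel} collects the preliminaries. Section~\ref{sec:geom} describes a crack at a single scale, and Section~\ref{sec:rigid} attaches rigid motions to the phases. Sections~\ref{sec:reg} and~\ref{sec:concl} treat cracks satisfying an upper density bound, which is removed in Section~\ref{sec:gen}. Section~\ref{sec:mu} contains the consequences for $GBD(\Omega)$ and $\mu_{u,r}$.

\section{Notation and preliminary results}\label{sec:prel}

We write $|A|$ for the Lebesgue measure of $A$, $A^{(1)}$ for its points of density one, and $\partial^*A$ for its essential boundary in $\Rd$. Inclusions between sets of finite $\hd$ measure are understood up to $\hd$-null sets. If $B$ is a ball or a cube, $tB$ is its concentric dilate. Dyadic cubes are half-open, $\ell(Q)$ is the side of $Q$, and $\hat Q$ is its parent. Two cubes \emph{touch} if their closures intersect. Unless otherwise stated, the constants $c,C>0$ depend only on $d$, and on $p$ when it is present.

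\medskip\noindent\textbf{Rigid motions.} A \emph{rigid motion} is an affine map of $\Rd$ with skew-symmetric gradient. If $a$ is affine, $B$ is a ball of radius $\rho$, and $A\subset B$ satisfies $|A|\ge\delta|B|$, then
\begin{equation}\label{eq:affine}
\sup_B|a|+\rho|\nabla a|\le C_\delta\sup_A|a|.
\end{equation}
By the Korn--Poincar\'e and trace inequalities \cite{Temam}, for every open cube $Q$ and every $v\in BD(Q)$ there is a rigid motion $b$ such that
\begin{equation}\label{eq:trace}
\big|E\big((v-b)\chi_Q\big)\big|(\Rd)\le C|Ev|(Q).
\end{equation}
For compactly supported $v\in BD(\Rd)$ we have $\|v\|_{L^{d/(d-1)}}\le C|Ev|(\Rd)$, and $BD(\Rd)$ embeds compactly in $L^1_{\rm loc}$.

\medskip\noindent\textbf{Partitions.} A \emph{Caccioppoli partition} of a bounded set is a countable partition $(P_j)_j$, up to null sets, whose \emph{total perimeter} $\sum_j\hd(\partial^*P_j)$ is finite. We use the following facts (see \cite[Sections 3.5 and 4.4]{AFP}). Given countably many disjoint sets of finite perimeter, $\hd$-a.e.\ point lies on the essential boundary of at most two of them. In a Caccioppoli partition of an open set, $\hd$-a.e.\ point has either density $1$ for one piece or density $1/2$ for two pieces. Partitions of a cube with bounded total perimeter, ordered by decreasing volume, are compact for the $L^1$ convergence of each piece.

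The \emph{boxes} of a bounded set $A$ of finite perimeter are the maximal dyadic cubes $R$ with $|A\cap R|>2^{-d-1}|R|$. They are disjoint, cover almost all of $A$, and satisfy $|A\cap R|\le|R|/2$. The relative isoperimetric inequality gives
\begin{equation}\label{eq:box}
\ell(R)^{d-1}\le C\hd(\partial^*A\cap R).
\end{equation}

\medskip\noindent\textbf{Functions of generalised bounded deformation.} For $\xi\in\Sd$ and $y\in\Pi^\xi:=\xi^\perp$ we set $B^\xi_y:=\{t:y+t\xi\in B\}$ and $u^\xi_y(t):=u(y+t\xi)\cdot\xi$. A measurable function $u\colon U\to\Rd$, with $U\subset\Rd$ open, belongs to $GBD(U)$ if there is a bounded positive measure $\lambda$ such that, for every $\xi\in\Sd$, almost all slices $u^\xi_y$ are in $BV_{\rm loc}$ and
\[
\int_{\Pi^\xi}\Big(|Du^\xi_y|(B^\xi_y\setminus J^1_{u^\xi_y})+\mathcal H^0(B^\xi_y\cap J^1_{u^\xi_y})\Big)\dd\hd(y)\le\lambda(B)
\]
for all Borel sets $B\subset U$. It belongs to $GSBD(U)$ if, in addition, these slices are in $SBV_{\rm loc}$. We refer to \cite{DM} for the jump set $J_u$, the approximate symmetric gradient $\E u$, and their slicing properties. The space $GSBD^p(U)$ consists of the $u\in GSBD(U)$ with $\E u\in L^p$ and $\hd(J_u)<\infty$.

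\begin{definition}
A \emph{crack} is a Borel set $J$ with $\hd(J)<\infty$. It is \emph{$M$-regular} if $\hd(J\cap B_\rho(x))\le M\rho^{d-1}$ for all $x\in\Rd$ and $\rho>0$. A function $u\in GBD(U)$ is \emph{controlled outside $J$} by a bounded positive measure $m$ if
\[
\int_{\Pi^\xi}|Du^\xi_y|\big((B\setminus J)^\xi_y\big)\dd\hd(y)\le m(B)
\]
for all $\xi\in\Sd$ and all Borel sets $B\subset U$.
\end{definition}

\begin{remark}\label{rem:control}
(a) If $u\in GBD(\Omega)$, then $J^1_u$ is a crack and $\lambda$ controls $u$ outside it (see \cite[Section 2]{DMD}). Considering $u/r$, we see that $J^r_u$ is a crack outside which $u$ is controlled. By \cite[Theorem 8.1]{DMD} one can take $m=|\mu_{u,r}|$.

(b) If $u\in GSBD^p(U)$ and $J_u\subset J$, then $u$ is controlled outside $J$ by $|\E u|\dd x$.

(c) If $\hd(\partial\Omega)<\infty$, almost every line in a given direction meets $\partial\Omega$ in a finite set. Hence extension by zero preserves $GBD$ and $GSBD^p$, and it preserves control by $m$ once $\partial\Omega$ is added to the crack.

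(d) Let $G$ have finite perimeter. On almost every line in a given direction, $\partial^*G$ is a finite set, and each complementary interval lies in $G^{(1)}$ or in $(\Rd\setminus G)^{(1)}$ (see \cite[Theorem 3.108]{AFP}). Hence multiplication by $\chi_G$ preserves $GBD(\Rd)$ and $GSBD^p(\Rd)$. If $m$ controls $u$ outside $J$, then $m\mres G^{(1)}$ controls $u\chi_G$ outside $(J\cap G^{(1)})\cup\partial^*G$. This set contains $J_{u\chi_G}$ if $J_u\subset J$.
\end{remark}

The next theorem, from \cite[Theorems 1.1 and 1.2]{CCS}, is needed only for $p>1$. By scaling, its constants do not depend on the cube.

\begin{theorem}\label{thm:CCS}
Let $Q$ be an open cube, $1<p<\infty$, and $u\in GSBD^p(Q)$. There exist $\omega\subset Q$ and $w\in W^{1,p}(Q;\Rd)$ such that $w=u$ in $Q\setminus\omega$, $\hd(\partial^*\omega)\le C\hd(J_u)$, and $\|\E w\|_{L^p(Q)}\le C\|\E u\|_{L^p(Q)}$.
\end{theorem}

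As shown in \cite{CCS}, it follows that the approximate gradient $\nabla u$ of such a function exists a.e.

\medskip\noindent\textbf{Lines.} Let ${\rm d}L$ be the measure on straight lines $L=y+\R\xi$ obtained by integrating in $y\in\Pi^\xi$ and averaging in $\xi\in\Sd$. For Borel sets $A$ and measurable $f\ge0$ we have
\begin{gather}
\int\mathcal H^0(L\cap A)\dd L\le\hd(A),\label{eq:crofton}\\
\iint f(x,x')\dd x\dd x'=c_d\int\!\!\int_L\!\int_Lf(x,x')|x-x'|^{d-1}\dd\mathcal H^1(x)\dd\mathcal H^1(x')\dd L.\label{eq:BP}
\end{gather}
A pair $(x,x')$ is \emph{free} if $[x,x']\cap J=\emptyset$. Sets of pairs or lines defined by conditions of this kind are measurable by the projection theorem. We set
\[
e_u(x,x'):=\big|(u(x')-u(x))\cdot(x'-x)\big|\big/|x'-x|,
\]
which does not change when a rigid motion is added to $u$. Suppose that $m$ controls $u\in GBD(\Rd)$ outside $J$, and let $m_L$ be the measure $|Du^\xi_y|$, carried to $L$ and restricted to $L\setminus J$. Then
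\begin{equation}\label{eq:mL}
\int m_L(B)\dd L\le m(B),\qquad e_u(x,x')\le m_L([x,x'])\ \text{ for a.e.\ free pair},
\end{equation}
where in the second inequality $L$ is the line through $x$ and $x'$.

The following lemma reduces arbitrary cracks to regular ones.

\begin{lemma}\label{lem:regular}
There is $M_0=M_0(d)\ge2$ with the following property. Given $M\ge M_0$, a crack $J$, and a dyadic cube $Q_0$, there is a family $\mathcal M\ni Q_0$ of dyadic subcubes of $Q_0$ such that
\[
\sum_{Q\in\mathcal M\setminus\{Q_0\}}\ell(Q)^{d-1}\le\frac4M\hd(J\cap Q_0),
\]
and, setting $G_Q:=Q\setminus\bigcup\{Q'\in\mathcal M:Q'\subsetneq Q\}$, the crack $J_Q:=(J\cap G_Q)\cup\partial^*G_Q$ is $CM$-regular for every $Q\in\mathcal M$.
\end{lemma}

Since the sum is finite, the disjoint sets $G_Q$ cover almost all of $Q_0$, and $\partial^*G_Q\subset\bigcup_{Q'\in\mathcal M}\partial Q'$. Note also that $G_Q^{(1)}\subset G_Q$.

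\begin{proof}
Let $\sigma:=\hd\mres(J\cap Q_0)$. For a dyadic side $h<\ell(Q_0)$, let $\mathcal F$ be the family of maximal cubes among those with $\ell(Q)\le h$ and $\sigma(Q)>M\ell(Q)^{d-1}$. The upper $(d-1)$-density of $\sigma$ is at most $1$ at $\sigma$-a.e.\ point. Hence, if $M_0$ is large, we can fix $h$ so that $\sigma(\bigcup\mathcal F)\le\sigma(Q_0)/2$.

We select the cubes of $\mathcal F$, and then examine the cubes $S\subsetneq Q_0$ of side $2h,4h,\dots$ in this order. We select $S$ if
\[
\phi(S):=\sigma\Big(S\setminus\bigcup S'\Big)+\sum\ell(S')^{d-1}>M\ell(S)^{d-1},
\]
where $S'$ runs over the maximal selected cubes strictly contained in $S$. The sum $\Sigma$ of $\ell(S)^{d-1}$ over all selected cubes is finite, and adding the inequalities that caused their selection gives $M\Sigma\le\sigma(Q_0)+\Sigma$. Thus $\Sigma\le2\sigma(Q_0)/M$.

Let $S\subset Q_0$ be contained in no cube of $\mathcal F$. If $\ell(S)\le h$, then $\phi(S)\le\sigma(S)\le M\ell(S)^{d-1}$. Otherwise each child of $S$ contributes at most $M(\ell(S)/2)^{d-1}$, so that $\phi(S)\le2M\ell(S)^{d-1}$.

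We repeat the construction inside each cube of $\mathcal F$, and so on, and let $\mathcal M$ consist of $Q_0$ and all selected cubes. The mass is at least halved in each round, which gives the bound on the sum. Finally, let $Q$ be $Q_0$ or a cube selected in the first round and not in $\mathcal F$. If a dyadic cube $S\subset Q$ meets $G_Q$, then $J_Q$ has measure at most $2d\,\phi(S)$ in the interior of $S$. If $S$ does not meet $G_Q$, this measure is zero. Hence $J_Q$ is $CM$-regular. The other rounds are identical.
\end{proof}

\section{The geometry of a crack at a single scale}\label{sec:geom}

Let $J$ be a crack, $K\ge2$, and let $B$ be a ball of radius $\rho$. We call $B$ \emph{$K$-simple} if the lines $L$ with $\diam(L\cap J\cap KB)>\rho/K$ have measure at most $\rho^{d-1}/K$. A pair $(x,x')$, lying on the line $L$, is \emph{anchored} (for $B$ and $K$) if
\begin{equation}\label{eq:anch}
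\rho/K\le\dist(z,L\cap J)\le K\rho
\end{equation}
for every $z\in[x,x']$. Anchored pairs are free. If $\rho=1$ and $B$ is $K$-simple, \eqref{eq:BP} gives, for $0<s\le1\le t\le K$,
\begin{equation}\label{eq:short}
\big|\{(x,x')\in tB\times tB\text{ not free}:|x-x'|<s\}\big|\le Ct^{d-1}s^d(s+1/K).
\end{equation}

\begin{lemma}\label{lem:dich}
Let $\e\in(0,1)$. If $K$ is sufficiently large, depending on $d$ and $\e$, then every $K$-simple ball $B$ of radius $1$ satisfies one of the following conditions:
\begin{enumerate}
\item[(I)] for every measurable $A$ with $|B\cap A|\ge\e$ and $|B\setminus A|\ge\e$, the free pairs in $(KB\cap A)\times(KB\setminus A)$ have measure at least $1/K$;
\item[(II)] a hyperplane meeting $B$ divides $\frac32B$ into two parts $F^\pm$ such that all pairs in $(F^+\times F^+)\cup(F^-\times F^-)$, except for a set of measure at most $\e^3$, are anchored; moreover, $\hd(J\cap\frac32B)\ge c$, with $c=c(d)>0$.
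\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that both conditions fail for cracks $J_n$ and numbers $K_n$ with $\sum_n1/K_n<\infty$. Let $A_n$ be a set violating (I). By \eqref{eq:short}, for $0<s\le1\le t$,
\[
\limsup_{n\to\infty}s^{-d}\iint_{(tB)^2\cap\{|x-x'|<s\}}|\chi_{A_n}(x)-\chi_{A_n}(x')|\dd x\dd x'\le Ct^{d-1}s.
\]
Comparing $\chi_{A_n}$ with its mollifications, we find a subsequence converging in $L^1_{\rm loc}(\Rd)$ and a.e.\ to some $\chi_A$, with $|B\cap A|\ge\e$ and $|B\setminus A|\ge\e$. The Borel--Cantelli lemma gives two properties. For a.e.\ line $L$, the sets $Z_n(L):=L\cap J_n\cap K_nB$ have diameter at most $1/K_n$ for large $n$. For a.e.\ $(x,x')\in A\times(\Rd\setminus A)$, the segment $[x,x']$ meets $J_n$ for large $n$.

Consider a.e.\ line $L$ and a.e.\ ordered triple $x,z,x'$ on it. If $\chi_A(x)=\chi_A(x')\ne\chi_A(z)$, then both $[x,z]$ and $[z,x']$ meet $Z_n(L)$ for large $n$, so that $Z_n(L)\to\{z\}$. This holds for at most one $z\in L$. Hence $tx+(1-t)x'\in A$ for a.e.\ $(x,x',t)\in A\times A\times(0,1)$. In other words, $\chi_{tA}*\chi_{(1-t)A}$ vanishes a.e.\ outside $A$ for a.e.\ $t$, and then for every $t\in(0,1)$ by the $L^1_{\rm loc}$ continuity of dilations. This convolution is lower semicontinuous, and it is positive at $tx+(1-t)x'$ whenever $x,x'\in A^{(1)}$. Therefore $A^{(1)}$ is convex. The same applies to $\Rd\setminus A$, so $A$ is equivalent to a half-space, whose boundary $\Pi$ meets $B$.

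It follows that, for a.e.\ $L$, the set $Z_n(L)$ is nonempty for large $n$ and converges to the point $L\cap\Pi$. Consequently, a.e.\ pair of points on the same side of $\Pi$ is anchored for large $n$. Also, a.e.\ line meeting $\Pi\cap\frac32B$ meets $J_n\cap\frac32B$ for large $n$, and the measure of these lines is bounded below by a dimensional constant. By dominated convergence and \eqref{eq:crofton}, (II) holds for large $n$, a contradiction.
\end{proof}

We now fix a small $\e=\e(d)$, subject to finitely many conditions in Section~\ref{sec:rigid}, and then $K=K(d)\ge\e^{-3}$ as in Lemma~\ref{lem:dich}. For a dyadic cube $Q$, let $B_Q$ be the concentric ball of radius $\rho_Q:=3\sqrt d\,\ell(Q)$. Then $KB_Q\subset KB_S$ if $Q\subset S$, and
\begin{equation}\label{eq:incl}
\tfrac32B_Q\subset B_{Q'}\quad\text{if $Q'$ touches $Q$ and $\ell(Q')=2\ell(Q)$.}
\end{equation}

\begin{definition}
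The cube $Q$ is \emph{simple} if $B_Q$ is $K$-simple, and \emph{tangled} otherwise. A simple cube is \emph{solid} if, after rescaling, $B_Q$ satisfies (I), and \emph{split} otherwise. A solid cube has one \emph{phase}, namely $B_Q$. A split cube has two phases, namely a fixed choice of the sets $F^\pm$ in (II).
\end{definition}

Each phase contains a ball of radius $\rho_Q/4$, and the phases of $Q$ cover almost all of $B_Q$. We fix a phase $F(Q)$ with $|F(Q)\cap Q|\ge|Q|/2$. By (II),
\begin{equation}\label{eq:splitmass}
\ell(Q)^{d-1}\le C\hd(J\cap\tfrac32B_Q)\quad\text{if $Q$ is split.}
\end{equation}

\begin{lemma}\label{lem:pack}
For every dyadic cube $S$ we have
\[
\sum_{Q\subset S\text{ tangled}}\ell(Q)^{d-1}\le C\hd(J\cap KB_S).
\]
\end{lemma}

\begin{proof}
Let $L$ be a line for which $Z:=L\cap J\cap KB_S$ has $n<\infty$ points. We claim that at most $Cn$ cubes $Q\subset S$ satisfy $\diam(Z\cap KB_Q)>\rho_Q/K$. Integrating over $L$ and using \eqref{eq:crofton} then gives the result.

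Enumerate $Z$ so that each $z_j$ is a point of $Z$ farthest from $\{z_1,\dots,z_{j-1}\}$, and call this distance $s_j$, with $s_1:=\infty$. For every $s>0$, each point of $Z$ is within distance $s$ of some $z_j$ with $s_j>s$. Given $Q$ as above, we apply this with $s=\rho_Q/(3K)$ to two points realising the diameter. We obtain $z_i,z_j\in\frac32KB_Q$ with $i<j$ and $s_j>s$. Thus $\rho_Q/(3K)<s_j\le|z_i-z_j|\le3K\rho_Q$. For each $j$, at most $C$ dyadic cubes satisfy these conditions on size and position.
\end{proof}

\section{An auxiliary family of rigid motions}\label{sec:rigid}

In this section $u\in GBD(\Rd)$ is controlled by $m$ outside $J$. If $Q$ is solid, let $\mathcal V_Q$ be the set of free pairs in $KB_Q\times KB_Q$. If $Q$ is split, let $\mathcal V_Q$ be the set of anchored pairs in $KB_Q\times KB_Q$. We define $\gamma_Q$ as the least $\gamma\ge0$ such that
\[
|\mathcal V_Q\cap\{e_u>\gamma\}|\le\rho_Q^{2d}/(2K).
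\]

\begin{lemma}\label{lem:rigid}
For every phase $F$ of a simple cube $Q$ there is a rigid motion $a_F$ such that
\[
|\{x\in F:|u(x)-a_F(x)|>C\gamma_Q\}|\le\e\rho_Q^d.
\]
\end{lemma}

\begin{proof}
We may assume $\rho_Q=1$. Let $\gamma:=\gamma_Q$ and $\mathcal G:=\mathcal V_Q\cap\{e_u\le\gamma\}$.

\smallskip\noindent\emph{Step 1.} We first control $u$ on a small set, by the simplex argument of \cite{CCF}. For $0<s\le1/4$ there is a ball $B'\subset F$ of radius $s$ with
\[
|(B'\times B')\setminus\mathcal G|\le C(s+\e^3s^{-2d})|B'|^2,
\]
where $C$ does not depend on $\e$ or $K$. If $Q$ is split, any such ball will do. If $Q$ is solid, we average over the centres in $\frac12B_Q$ and use \eqref{eq:short}. We choose $s=s(d)$ and then $\e$ so that this proportion is small and $\e\le|B'|/2$.

By Fubini's theorem and Chebyshev's inequality, there are vertices $x_0,\dots,x_d\in B'$ of a simplex of volume at least $c$ such that $(x_i,x_j)\in\mathcal G$ for $i\ne j$, and such that the set $A$ of points $x\in B'$ with $(x,x_i)\in\mathcal G$ for all $i$ has measure at least $|B'|/2$. The tensors $(x_i-x_j)\otimes(x_i-x_j)$ span the symmetric matrices. Hence the affine map interpolating $u$ at the vertices has symmetric gradient bounded by $C\gamma$. So there is a rigid motion $a_F$ such that $w:=u-a_F$ satisfies $|w(x_i)|\le C\gamma$. For $x\in A$ we get $|w(x)\cdot(x-x_i)|\le C\gamma$ for all $i$. Taking differences, we obtain $|w|\le C_1\gamma$ on $A$, for some $C_1\ge1$.

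\smallskip\noindent\emph{Step 2.} Let $A_t:=\{|w|\le t\gamma\}$, and suppose that $|F\setminus A_T|>\e$ for some $T>C_1$. Then
\begin{equation}\label{eq:cut}
\big|\mathcal G\cap\big(A_t\times(\Rd\setminus A_t)\big)\big|\ge1/(2K)\quad\text{for }C_1\le t\le T.
\end{equation}
In the solid case this follows from (I). In the split case the left-hand side is at least $\e^2-\e^3-1/(2K)$, which suffices for $\e\le1/2$.

Let $(x,x')\in\mathcal G$ with $w(x')\ne0$, and let $\vartheta$ be the angle between $w(x')$ and $x'-x$. Since $|w(x')||\cos\vartheta|\le|w(x)|+\gamma$, the set of $t\ge1$ with $|w(x)|\le t\gamma<|w(x')|$ has measure at most $\log(2/|\cos\vartheta|)$ with respect to ${\rm d}t/t$. The integral of this quantity over $x\in KB_Q$ is bounded uniformly in $x'$. Integrating \eqref{eq:cut} against ${\rm d}t/t$ we obtain $\log(T/C_1)\le C$, which proves the lemma.
\end{proof}

We take $\e$ so small that $\e\rho_Q^d\le|Q|/4$. Then
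\begin{equation}\label{eq:quarter}
|u-a_{F(Q)}|\le C\gamma_Q\quad\text{on a subset of $Q$ of measure at least }|Q|/4.
\end{equation}

Let $Q$ and $Q'$ be simple cubes as in \eqref{eq:incl}. For each phase $F$ of $Q$ we choose one phase $F'$ of $Q'$ with $|F\cap F'|\ge|F|/2$, and we say that $F$ and $F'$ are \emph{linked}. Links do not depend on $u$. For $\e$ small, Lemma~\ref{lem:rigid} and \eqref{eq:affine} give
\begin{equation}\label{eq:link}
\sup_{B_{Q'}}|a_F-a_{F'}|+\ell(Q)|\nabla a_F-\nabla a_{F'}|\le C(\gamma_Q+\gamma_{Q'}).
\end{equation}

The next lemma allows us to add the numbers $\gamma_Q$ over many scales. Nonnegative numbers $\alpha_Q$ are called \emph{Carleson weights} with constant $\Lambda$ if
\[
\sum_{Q\subset S}\alpha_Q\ell(Q)^{d-1}\le\Lambda\ell(S)^{d-1}\quad\text{for every dyadic cube }S.
\]
A family of cubes is \emph{Carleson} if its indicator function has this property.

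\begin{lemma}\label{lem:sum}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\ell(Q)^{d-1}\gamma_Q\le Cm(KB_Q)$ for every simple cube $Q$.
\item[(b)] $\sum_{Q\text{ split}}\ell(Q)^{d-1}\gamma_Q\le Cm(\Rd)$.
\item[(c)] Let $\alpha_Q$ be Carleson weights with constant $\Lambda$, and let $\Psi_\ell:=\sum_{\ell(Q)\le\ell}\alpha_Q\chi_{KB_Q}$. Let $\beta_Q\ge0$ vanish except for finitely many simple cubes, and assume that $\sum_{\ell(Q)\le\ell}\beta_Q\chi_{KB_Q}\le\Lambda(1+\Psi_\ell)$ for every dyadic side $\ell$. Then
\[
\sum_Q\beta_Q\ell(Q)^{d-1}\gamma_Q\le C_\Lambda m(\Rd).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal L$ be a set of lines of measure at most $c_0\ell(Q)^{d-1}$. If $c_0=c_0(d)$ is small, by \eqref{eq:BP} the pairs of $\mathcal V_Q$ lying on these lines have measure at most $\rho_Q^{2d}/(4K)$. Applying Chebyshev's inequality to the remaining pairs, together with \eqref{eq:BP} and \eqref{eq:mL}, we get
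\begin{equation}\label{eq:cheb}
\ell(Q)^{d-1}\gamma_Q\le C\int_{L\notin\mathcal L}m_L(KB_Q)\dd L.
\end{equation}
The choice $\mathcal L=\emptyset$ gives (a). If $Q$ is split, in \eqref{eq:cheb} we may replace $KB_Q$ by the set of $z\in L\cap KB_Q$ that satisfy \eqref{eq:anch} with $\rho=\rho_Q$. For given $L$ and $z$ this occurs for at most $C$ cubes, whence (b).

For (c), fix $Q$. Let $n(L)$ be the sum of $\alpha_{Q'}$ over the cubes $Q'$ with $\ell(Q')\le\ell(Q)$ such that $KB_{Q'}$ meets $L\cap KB_Q$. All cubes that can occur lie in at most $C$ dyadic cubes of side $\ell(Q)$, so that $\int n(L)\dd L\le C\Lambda\ell(Q)^{d-1}$. We can therefore use $\mathcal L=\{n>\Lambda'\}$ in \eqref{eq:cheb}, with $\Lambda':=C\Lambda/c_0$. Since $\Psi_{\ell(Q)}\le n(L)$ on $L\cap KB_Q$, we obtain
\[
\ell(Q)^{d-1}\gamma_Q\le Cm\big(KB_Q\cap\{\Psi_{\ell(Q)}\le\Lambda'\}\big).
\]
Given $x$, consider the cubes with $\beta_Q>0$ for which $x$ belongs to the set on the right. Applying the hypothesis with the largest of their sides, we see that the sum of their weights $\beta_Q$ is at most $\Lambda(1+\Lambda')$. This proves (c).
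\end{proof}

\section{The case of a regular crack}\label{sec:reg}

This section and the next are devoted to the following result. In both, constants may also depend on $M$.

\begin{proposition}\label{prop:reg}
Let $J$ be an $M$-regular crack and let $Q_0$ be a dyadic cube. There is a Caccioppoli partition $(P_j)_j$ of $Q_0$, of total perimeter at most $C\ell(Q_0)^{d-1}$, with the following properties.
\begin{enumerate}
\item[(a)] If $m$ controls $u\in GBD(\Rd)$ outside $J$, there are rigid motions $a_j$ such that $v:=\sum_j(u-a_j)\chi_{P_j}$ belongs to $BD(\Rd)$ and $|Ev|(\Rd)\le Cm(\Rd)$.
\item[(b)] If $1<p<\infty$, $u\in GSBD^p(\Rd)$, and $J_u\subset J$, there are skew-symmetric matrices $A_j$ such that $\sum_j\int_{P_j}|\nabla u-A_j|^p\dd x\le C\int_{\Rd}|\E u|^p\dd x$.
\end{enumerate}
\end{proposition}

We fix $h=2^{-k}\ell(Q_0)$ and construct a partition at resolution $h$; no constant will depend on $h$. Until the passage to the limit, \emph{cube} means dyadic subcube of $Q_0$ of side at least $h$. The cubes of side $h$ are called \emph{cells}.

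Let $N:=30\sqrt d\,K$, so that $KB_Q$ has radius $N\ell(Q)/10$. Two cubes are \emph{neighbours} if they have the same side $\ell$ and distance at most $3N\ell$. Each cube is its own neighbour, and parents of neighbours are neighbours. A cube is \emph{safe} if all its neighbours are simple.

Fix $n_0=n_0(d)$ with $2^{n_0}>3N$. A simple cube $R$ is \emph{joined} if it is solid, or if its two phases are connected by a path of at most $4n_0+8$ links. In the latter case, let $\mathcal N(R)$ be the set of cubes visited by one such path; in all other cases let $\mathcal N(R):=\emptyset$. These cubes have sides comparable to $\ell(R)$ and distance at most $C\ell(R)$ from $R$. By \eqref{eq:link} and \eqref{eq:affine}, for any phases $F,F'$ of a joined cube $R$,
\begin{equation}\label{eq:joined}
\sup_R|a_F-a_{F'}|+\ell(R)|\nabla a_F-\nabla a_{F'}|\le C\sum_{Q\in\mathcal N(R)}\gamma_Q.
\end{equation}

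We define recursively a family of cubes called \emph{tops}, starting from $Q_0$. If a top is not safe, its children (if any) are tops. If a top $R$ is safe, we proceed as follows.
\begin{enumerate}
\item[(i)] Let $Q\subset R$ be such that all cubes from $Q$ to $R$ are simple. Following the links to the successive parents, each phase $F$ of $Q$ has an \emph{ancestor} in each of these cubes. If $R$ is not joined, the \emph{label} of $F$ is its ancestor in $R$. If $R$ is joined, the label of $F$ is $F(R)$.
\item[(ii)] A cube $Q$ as in (i) is a \emph{leak} if it has two phases with different labels which are connected by a path of at most four links.
\item[(iii)] The \emph{stopping cubes} of $R$ are the maximal cubes contained in $R$ which are not safe or are neighbours of a leak. They are declared tops. The \emph{tree} $\mathcal T(R)$ consists of the cubes contained in $R$ and in no stopping cube of $R$.
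\end{enumerate}
There are no leaks if $R$ is joined. Hence $R$ itself is never a leak, and $R\in\mathcal T(R)$. Distinct trees are disjoint. Each safe cell belongs to a tree, and each unsafe cell is a top.

Let $\mathcal T^*(R)$ be the family of cubes contained in $R$ that have a neighbour in $\mathcal T(R)$. These cubes are simple and are not leaks, and their ancestors up to $R$ belong to $\mathcal T^*(R)$. In particular, their phases have labels. Each cube belongs to at most $C$ of the families $\mathcal T^*(R)$.

The partition $\mathcal P^h$ is defined as follows. Each unsafe cell is a piece. For each safe top $R$ and each label, the union of the cells $q\in\mathcal T(R)$ for which $F(q)$ has that label is a piece. This partition depends only on $J$, $Q_0$, and $h$.

\begin{lemma}\label{lem:trees}
The construction has the following properties.
\begin{enumerate}
\item[(a)] Linked phases of cubes of $\mathcal T^*(R)$ have the same label.
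\item[(b)] Every safe stopping cube is joined.
\item[(c)] The family of tops is Carleson, with constant $C$.
\item[(d)] The total perimeter of $\mathcal P^h$ is at most $C\ell(Q_0)^{d-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a counterexample $F,F'$, with cubes $Q,Q'$ and $\ell(Q')=2\ell(Q)$, for which $\ell(Q)$ is maximal. By (i) we have $Q'\ne\hat Q$. Hence $\hat Q\ne R$, and the parent $Z$ of $\hat Q$ belongs to $\mathcal T^*(R)$ and touches $Q'$. Let $\hat F$ be the ancestor of $F$ in $\hat Q$, and let $G,G'$ be the phases of $Z$ linked to $\hat F,F'$. The phase $G$ has the label of $F$ and, by maximality, $G'$ has the label of $F'$. The path $G,\hat F,F,F',G'$ shows that $Z$ is a leak, a contradiction.

(b) A safe stopping cube $X$ of $R$ is a neighbour of a leak $Z$. Let $Z'$ be the ancestor of $Z$ of side $\min\{2^{n_0+1}\ell(X),\ell(R)\}$. The ancestors in $Z'$ of the two phases of $Z$ have different labels. Thus they are the two phases of $Z'$, and they are connected by at most $2n_0+6$ links. If $Z'\ne R$, the ancestor of $X$ of side $2^{n_0}\ell(X)$ touches $Z'$, because their distance is less than this side. If $Z'=R$, then $Z'$ is an ancestor of $X$. In both cases each phase of $X$ is connected to a phase of $Z'$ by at most $n_0+1$ links. So $X$ is joined.

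(c) By Lemma~\ref{lem:pack} and the regularity of $J$, the tangled cubes form a Carleson family. The same then holds for the family $\mathcal U$ consisting of $Q_0$, the unsafe cubes, and their children. Every top outside $\mathcal U$ is a safe stopping cube of a top $R$ that is not joined, and $R\in\mathcal U$ by (b).

Fix such an $R$, and choose for each of its safe stopping cubes $X$ a neighbouring leak $Z_X$. Suppose that $\frac32B_{Z_X}$ meets $\frac32B_{Z_{X'}}$ and that $\ell(X')<\ell(X)$. Then the ancestor of $X'$ of side $\ell(X)$ has distance at most $(\frac32N+8\sqrt d)\ell(X)$ from $Z_X$. It is therefore a neighbour of $Z_X$, against the maximality of $X'$. Hence the balls $\frac32B_{Z_X}$ have bounded overlap. By \eqref{eq:splitmass} and regularity, for every cube $S$,
\[
\sum_{X\subset S}\ell(X)^{d-1}\le C\min\{\ell(S),\ell(R)\}^{d-1}.
\]
If some stopping cube of $R$ is strictly contained in $S$, then either $R\subset S$ or $S\in\mathcal T(R)$, and the latter holds for at most one $R$. Summing over $R\in\mathcal U$ we obtain (c).

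(d) Consider a face between cells $q,q'$ in different pieces. If it does not lie on the boundary of a top, then $q$ and $q'$ belong to the same tree $\mathcal T(R)$, and $F(q),F(q')$ have different labels. Both are linked to phases of $\hat q$, so $\hat q$ is split by (a). By \eqref{eq:splitmass}, $R$ contains at most $C(\ell(R)/h)^{d-1}$ split cubes of side $2h$. The total perimeter is thus at most $C\sum_{R\text{ top}}\ell(R)^{d-1}$, and we conclude by (c).
\end{proof}

\section{Conclusion of the proof for a regular crack}\label{sec:concl}

Let $m$ control $u\in GBD(\Rd)$ outside $J$. We define $u^h:=a_{F(q)}$ on each safe cell $q$, and $u^h:=0$ elsewhere. We first prove the two estimates for $u^h$ and $\mathcal P^h$.

\begin{lemma}\label{lem:p1}
There is $v^h\in BD(\Rd)$, vanishing outside $Q_0$, such that $u^h-v^h$ is a rigid motion on each piece of $\mathcal P^h$ and $|Ev^h|(\Rd)\le Cm(\Rd)$.
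\end{lemma}

\begin{proof}
\emph{Step 1: Whitney cubes.} For a safe top $R$ consider the $1$-Lipschitz function
\[
\delta(x):=\min_{Q\in\mathcal T(R)}\big(N\ell(Q)+\dist(x,Q)\big)\ge Nh.
\]
Let $\mathcal W(R)$ be the family of maximal cubes $W\subset R$ with $N\ell(W)\le\inf_W\delta$. It is a partition of $R$ and contains all cells of $\mathcal T(R)$. If $W\ne R$, then $\inf_{\hat W}\delta<2N\ell(W)$. Hence some cube of $\mathcal T(R)$ of side at most $\ell(W)$ lies within $2N\ell(W)$ of $\hat W$, and its ancestor of side $\ell(W)$ is a neighbour of $W$. Thus $\mathcal W(R)\subset\mathcal T^*(R)$. Moreover,
\[
\tfrac12N\ell(W)\le\delta\le3N\ell(W)\quad\text{on }3KB_W.
\]
If $W'\in\mathcal W(R)$ touches $W$, this gives $N\ell(W')\le3N\ell(W)$, so that $\ell(W')\le2\ell(W)$. Let $\mathcal W'(R)\subset\mathcal T^*(R)$ consist of the cubes of $\mathcal W(R)$ and of their parents contained in $R$. The same inequalities show that the balls $KB_W$, $W\in\mathcal W'(R)$, have bounded overlap.

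Let $\mathcal W^s(R)$ be the family of split cubes in $\mathcal W'(R)$. By bounded overlap, \eqref{eq:splitmass}, and regularity, for every cube $S$,
\begin{equation}\label{eq:Ws}
\sum_{W\in\mathcal W^s(R),\,W\subset S}\ell(W)^{d-1}\le C\min\{\ell(S),\ell(R)\}^{d-1}.
\end{equation}
This sum is empty unless $R\subset S$ or $S\in\mathcal T^*(R)$.

\smallskip\noindent\emph{Step 2: a function on $R$.} For a phase $F$ of a cube $Q\in\mathcal T^*(R)$, with label $G$, let $w_F:=a_F-a_G$. By Lemma~\ref{lem:trees}(a), inequality \eqref{eq:link} holds with $w$ in place of $a$. Let $\Delta_Q:=\sup_Q|w_{F^+}-w_{F^-}|$ if $Q$ is split, and $\Delta_Q:=0$ if it is solid. We define
\[
U_R:=\sum_{W\in\mathcal W(R)}w_{F(W)}\chi_W.
\]
Let $W,W'\in\mathcal W(R)$ share part of a face, with $\ell(W)\le\ell(W')$. Set $Z:=W'$ if their sides differ, and $Z:=\hat W$ otherwise. Each of $F(W)$ and $F(W')$ is equal or linked to a phase of $Z$. The jump of $U_R$ on the common face is therefore at most $C(\gamma_W+\gamma_{W'}+\gamma_Z)+\Delta_Z$. Denoting by $R^\circ$ the interior of $R$, we get
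\begin{equation}\label{eq:EU}
|EU_R|(R^\circ)\le C\sum_{W\in\mathcal W'(R)}\ell(W)^{d-1}\gamma_W+C\sum_{W\in\mathcal W^s(R)}\ell(W)^{d-1}\Delta_W.
\end{equation}

For $Q\ne R$ we have $\Delta_Q\le\Delta_{\hat Q}+C(\gamma_Q+\gamma_{\hat Q})$. We iterate this from $W\in\mathcal W^s(R)$ up to the cube $Y_{R,W}$, defined as the first solid ancestor of $W$ in $R$, or as $R$ if there is none. This gives
\begin{equation}\label{eq:Delta}
\Delta_W\le C\sum_{W\subset Q\subset R,\ Q\text{ split}}\gamma_Q+C\gamma_{Y_{R,W}}+C\sum_{Q\in\mathcal N(R)}\gamma_Q.
\end{equation}
Here the last term bounds $\Delta_R$. Indeed, if $R$ is joined we use \eqref{eq:joined}, while otherwise $w_F=0$ for both phases of $R$.

\smallskip\noindent\emph{Step 3: summation over the trees.} We claim that
\begin{equation}\label{eq:sumEU}
\sum_{R\text{ safe top}}|EU_R|(R^\circ)\le Cm(\Rd).
\end{equation}
Inserting \eqref{eq:Delta} in \eqref{eq:EU}, we have four sums to estimate.

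For the first sum in \eqref{eq:EU} we use Lemma~\ref{lem:sum}(c), taking for $\alpha$ the indicator function of the tops and $\beta_W:=\#\{R:W\in\mathcal W'(R)\}$. Each $R$ contributes at most $C$ to $\sum_{\ell(W)\le\ell}\beta_W\chi_{KB_W}(x)$. If it contributes and $\ell(R)\le\ell$, then $x\in KB_R$, so $R$ is counted in $\Psi_\ell(x)$. If it contributes and $\ell(R)>\ell$, then $\mathcal T^*(R)$ contains a cube $S$ of side $\ell$ with $x\in KB_S$, which happens for at most $C$ tops. So the hypothesis of the lemma holds.

In the first term of \eqref{eq:Delta}, a split cube $Q$ occurs only for the at most $C$ tops with $Q\in\mathcal T^*(R)$. By \eqref{eq:Ws}, the total coefficient of $\gamma_Q$ is at most $C\ell(Q)^{d-1}$, and Lemma~\ref{lem:sum}(b) applies.

The second term of \eqref{eq:Delta} gives $C\sum_Y\alpha_Y\ell(Y)^{d-1}\gamma_Y$, where $\alpha_Y\ell(Y)^{d-1}$ is the sum of $\ell(W)^{d-1}$ over the pairs $(R,W)$ with $Y_{R,W}=Y$. By \eqref{eq:Ws} and Lemma~\ref{lem:trees}(c),
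\[
\sum_{Y\subset S}\alpha_Y\ell(Y)^{d-1}\le C\sum_{R\subset S\text{ top}}\ell(R)^{d-1}+C\ell(S)^{d-1}\le C\ell(S)^{d-1}.
\]
So Lemma~\ref{lem:sum}(c) applies with $\beta=\alpha$.

By \eqref{eq:Ws}, the third term gives at most $C\sum_Q\alpha_Q\ell(Q)^{d-1}\gamma_Q$, where now $\alpha_Q$ is the number of safe tops $R$ with $Q\in\mathcal N(R)$. These are Carleson weights by Lemma~\ref{lem:trees}(c), and we again use Lemma~\ref{lem:sum}(c) with $\beta=\alpha$. This proves \eqref{eq:sumEU}.

\smallskip\noindent\emph{Step 4: gluing.} We apply \eqref{eq:trace} to $U_R$ on $R$ and on each stopping cube $X$ of $R$, obtaining rigid motions $b_R$ and $b_{R,X}$. The function
\[
v_R:=(U_R-b_R)\chi_R-\sum_X(U_R-b_{R,X})\chi_X
\]
satisfies $|Ev_R|(\Rd)\le C|EU_R|(R^\circ)$. On each piece coming from $\mathcal T(R)$, the difference $u^h-v_R$ is a rigid motion. Every other piece lies outside $R$ or inside a stopping cube of $R$, and there $v_R$ is a rigid motion. Hence $v^h:=\sum_Rv_R$ has the required properties.
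\end{proof}

Assume now that $u\in GSBD^p(\Rd)$, with $1<p<\infty$ and $J_u\subset J$, and take $m=|\E u|\dd x$. Let $s:=(1+p)/2$, let $\mathbf M$ be the uncentred maximal operator, and set
\[
f:=\big(\mathbf M|\E u|^s\big)^{1/s},\qquad\langle Q\rangle:=\Big(\frac1{|KB_Q|}\int_{KB_Q}|\E u|^s\dd x\Big)^{1/s}\le\inf_Qf.
\]
Then $\|f\|_{L^p}\le C\|\E u\|_{L^p}$, and $\gamma_Q\le C\ell(Q)\langle Q\rangle$ by Lemma~\ref{lem:sum}(a).

Given a small $\eta>0$, we call $Q$ \emph{light} if $\hd(J\cap\frac32B_Q)\le\eta\ell(Q)^{d-1}$. By regularity, the subcubes of $Q$ of side $2^{-k}\ell(Q)$ which are not light have total volume at most $C2^{-k}|Q|/\eta$. A simple light cube $Q$ is solid by \eqref{eq:splitmass}, and it satisfies
\begin{equation}\label{eq:light}
|\nabla u-\nabla a_{F(Q)}|\le C_\eta\langle Q\rangle\quad\text{on }Q\setminus\omega_Q,\qquad|\omega_Q|\le C\eta|Q|.
\end{equation}
Indeed, we apply Theorem~\ref{thm:CCS} with exponent $s$, followed by the isoperimetric inequality, the classical Korn inequality, and Chebyshev's inequality. We obtain such a set $\omega_Q$ and a rigid motion $a$ with $|\nabla u-\nabla a|+|u-a|/\ell(Q)\le C_\eta\langle Q\rangle$ on $Q\setminus\omega_Q$. By \eqref{eq:quarter} and \eqref{eq:affine} we may replace $a$ by $a_{F(Q)}$.

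\begin{lemma}\label{lem:pp}
There are skew-symmetric matrices $A_P$, $P\in\mathcal P^h$, such that
\[
\sum_{P\in\mathcal P^h}\int_P|\nabla u^h-A_P|^p\dd x\le C\int_{\Rd}|\E u|^p\dd x.
\]
\end{lemma}

\begin{proof}
Let $Q\in\mathcal T(R)$. On each cell $q\in\mathcal T(R)$ with $q\subset Q$ we set $g_Q:=|\nabla a_{F(q)}-\nabla a_F|$, where $F$ is the ancestor of $F(q)$ in $Q$. Elsewhere $g_Q:=0$. We claim that there are disjoint cubes $Q_i\in\mathcal T(R)$, contained in $Q$, such that
\begin{equation}\label{eq:sparse}
\sum_i|Q_i|\le\tfrac12|Q|,\qquad g_Q\le C\langle Q\rangle\chi_Q+\sum_ig_{Q_i}.
\end{equation}

Choose $k_0$ with $2^{-k_0}\le\eta^2$, and let $\ell_0:=2^{-k_0}\ell(Q)$. Let $D\subset Q$ be the union of the subcubes of side at most $\ell_0$ that are not light, of the sets $\omega_S$ for the light subcubes $S\in\mathcal T(R)$ of side $\ell_0$, and of the subcubes $S$ with $\langle S\rangle>\langle Q\rangle/\eta$. By the remarks above and the weak type inequality for $\mathbf M$, we have $|D|\le C\eta|Q|$. We fix $\eta$ so that $|D|\le|Q|/8$ and $|\omega_S|\le|S|/8$ in \eqref{eq:light}. Consider the maximal cubes $S\subset Q$ with $|D\cap S|>|S|/4$, and let $Q_i$ be those which belong to $\mathcal T(R)$. The first inequality in \eqref{eq:sparse} follows.

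Let $S\in\mathcal T(R)$ be contained in $Q$ and in no $Q_i$, so that $|D\cap S|\le|S|/4$ and $\langle S\rangle\le C\langle Q\rangle$. If $F$ is a phase of $S$ and $F'$ is its ancestor in $Q$, then
\begin{equation}\label{eq:chain}
|\nabla a_F-\nabla a_{F'}|\le C\langle Q\rangle.
\end{equation}
For $\ell(S)\ge\ell_0$ this follows from at most $k_0$ applications of \eqref{eq:link}. Otherwise, $S$ and its ancestor $S'$ of side $\ell_0$ are light, and $S\setminus(\omega_S\cup\omega_{S'})$ has positive measure. Thus \eqref{eq:light} gives $|\nabla a_{F(S)}-\nabla a_{F(S')}|\le C\langle Q\rangle$, and we are reduced to the previous case. One more link extends \eqref{eq:chain} to $S=Q_i$, since $\langle Q_i\rangle\le C\langle\hat Q_i\rangle\le C\langle Q\rangle$. This proves \eqref{eq:sparse}.

We iterate \eqref{eq:sparse} starting from each safe top $R$, and we call $\mathcal S$ the family of all cubes obtained, including the safe tops. The cubes of $\mathcal S\cap\mathcal T(R)$ contained in a cube $S$ have total volume at most $2|S\cap R|$, and there are none unless $R\subset S$ or $S\in\mathcal T(R)$. By Lemma~\ref{lem:trees}(c), $\sum_{Q\in\mathcal S,\,Q\subset S}|Q|\le C|S|$. Applying this to the maximal cubes of $\mathcal S$ in each superlevel set of a function $\psi\ge0$, we get $\sum_{Q\in\mathcal S}|Q|\inf_Q\psi\le C\int\psi\dd x$.

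Let $A_P:=\nabla a_G$ if $P$ has label $G$, and $A_P:=0$ if $P$ is an unsafe cell. By \eqref{eq:sparse} and \eqref{eq:joined},
\[
g:=\sum_P|\nabla u^h-A_P|\chi_P\le C\sum_{Q\in\mathcal S}\big(\inf_Qf\big)\chi_Q.
\]
For $\varphi\ge0$ we deduce
\[
\int g\varphi\dd x\le C\sum_{Q\in\mathcal S}|Q|\inf_Q(f\,\mathbf M\varphi)\le C\int f\,\mathbf M\varphi\dd x\le C\|\E u\|_{L^p}\|\varphi\|_{L^{p'}},
\]
and the lemma follows by duality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
By Lemma~\ref{lem:trees}(d), along a sequence $h\to0$ the pieces $P^h_j$ of $\mathcal P^h$, ordered by volume, converge in $L^1$ and a.e.\ to the pieces $P_j$ of a Caccioppoli partition with the required perimeter bound. Neither the sequence nor the partition depends on $u$. We discard the null pieces.

(a) The unsafe cells have total volume at most $Ch\ell(Q_0)^{d-1}$, and $\sum_{q\text{ safe}}|q|\gamma_q\le Ch\,m(\Rd)$ by Lemma~\ref{lem:sum}(a). These bounds are summable over dyadic $h$. Hence, for a.e.\ $x\in Q_0$, the cell $q$ containing $x$ is safe for small $h$, and $\gamma_q\to0$. If $u$ is also approximately continuous at $x$, then \eqref{eq:quarter} and \eqref{eq:affine} give $u^h(x)\to u(x)$.

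Along a subsequence, the functions $v^h$ of Lemma~\ref{lem:p1} converge in $L^1$ and a.e.\ to some $v\in BD(\Rd)$, with $|Ev|(\Rd)\le Cm(\Rd)$. The rigid motions that agree with $u^h-v^h$ on $P^h_j$ converge to $u-v$ a.e.\ on $P_j$. So $u-v$ is a rigid motion on $P_j$.

(b) For a.e.\ $x\in Q_0$ the cell containing $x$ is safe and light for small $h$. By \eqref{eq:light} and the approximate continuity of $\nabla u$, we have $\limsup_h|\nabla u^h-\nabla u|\le Cf$ a.e.\ in $Q_0$. Lemma~\ref{lem:pp} and Fatou's lemma then show that $A_{P^h_j}$ is bounded for each $j$. Along a subsequence it converges to some $A_j$, and Fatou's lemma gives
\[
\sum_j\int_{P_j}\big((|\nabla u-A_j|-Cf)^+\big)^p\dd x\le C\int_{\Rd}|\E u|^p\dd x.
\]
Since $\|f\|_{L^p}\le C\|\E u\|_{L^p}$, the proof is complete.
\end{proof}

\section{The general case}\label{sec:gen}

In this section $\Omega\subset\Rd$ is a bounded open set with $\hd(\partial\Omega)<\infty$, $J\subset\Omega$ is a crack, and
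\[
H:=\hd(J)+\hd(\partial\Omega).
\]

\begin{theorem}\label{thm:main}
There is a Caccioppoli partition $(P_j)_j$ of $\Omega$, depending only on $\Omega$ and $J$, such that $\sum_j\hd(\partial^*P_j)\le CH$ and the following properties hold.
\begin{enumerate}
\item[(a)] If $m$ controls $u\in GBD(\Omega)$ outside $J$, there are rigid motions $a_j$ such that $v:=u-\sum_ja_j\chi_{P_j}$ belongs to $BD(\Omega)$ and
\[
\|v\|_{L^{d/(d-1)}(\Omega)}+|Ev|(\Omega)\le Cm(\Omega).
\]
\item[(b)] If $1<p<\infty$, $u\in GSBD^p(\Omega)$, and $J_u\subset J$, there are skew-symmetric matrices $A_j$ such that
\[
\sum_j\int_{P_j}|\nabla u-A_j|^p\dd x\le C_p\int_\Omega|\E u|^p\dd x.
\]
\end{enumerate}
The constant $C$ depends only on $d$, and $C_p$ only on $d$ and $p$.
\end{theorem}

\begin{proof}
We extend all functions by zero and add $\partial\Omega$ to $J$, as in Remark~\ref{rem:control}(c). We apply Lemma~\ref{lem:regular} with $M=M_0$ in each box of $\Omega$, and let $\mathcal M$ be the union of the resulting families. By \eqref{eq:box}, $\sum_{Q\in\mathcal M}\ell(Q)^{d-1}\le CH$. For $Q\in\mathcal M$, let $\mathcal P_Q$ be the partition of $Q$ given by Proposition~\ref{prop:reg} for the crack $J_Q$.

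We divide each set $\Omega\cap G_Q$ according to the common refinement of the finitely many partitions $\mathcal P_{Q'}$ with $Q\subset Q'\in\mathcal M$. This defines $(P_j)_j$. The essential boundaries of these pieces lie in the union of $\partial\Omega$, of the sets $\partial Q$, and of the essential boundaries of the pieces of all $\mathcal P_Q$. This union has measure at most $CH$, and almost each of its points is counted at most twice. The perimeter bound follows.

(a) By Remark~\ref{rem:control}(d), $m\mres G_Q^{(1)}$ controls $u\chi_{G_Q}$ outside $J_Q$. Proposition~\ref{prop:reg}(a) gives $v_Q\in BD(\Rd)$, vanishing outside $Q$, such that $|Ev_Q|(\Rd)\le Cm(G_Q)$ and $u\chi_{G_Q}-v_Q$ is a rigid motion on each piece of $\mathcal P_Q$. The series $v:=\sum_Qv_Q$ converges in $BD(\Rd)$, has compact support, and satisfies the estimate. On a piece $P_j\subset G_Q$ only the terms with $Q'\supset Q$ are present, so $u-v$ is a rigid motion there.

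(b) We apply Proposition~\ref{prop:reg}(b) to $u\chi_{G_Q}$, restrict the left-hand side to $\Omega\cap G_Q$, and sum over $Q$.
\end{proof}

To reduce the interfaces outside $J$, we show that the small jumps of a piecewise rigid motion can be closed. The rule used below, which assigns each piece to the first sufficiently close candidate, is borrowed from the clustering method of \cite{CKR}.

\begin{proposition}\label{prop:small}
Let $a\in PR(\Omega)$ be defined on a partition of total perimeter at most $H_0$, and let $t>0$ and $0<\theta<1$. There is a piecewise rigid motion $a'$, defined on a Caccioppoli partition $(P'_k)_k$ of $\Omega$, such that $a-a'\in SBV(\Omega;\Rd)$ and
\begin{gather*}
\hd\Big(\Omega\cap\bigcup_k\partial^*P'_k\setminus J^t_a\Big)\le C\theta H_0,\\
H_0\|a-a'\|_{L^\infty(\Omega)}+|D(a-a')|(\Omega)\le C_\theta\,tH_0.
\end{gather*}
\end{proposition}

\begin{proof}
\emph{Step 1.} After a translation, $\Omega$ is contained in the interior of a dyadic cube $Q_0$. We apply Lemma~\ref{lem:regular}, with $M:=M_0/\theta$, to the union of the essential boundaries of the pieces $P_j$ of $a$. We then cut each set $P_j\cap G_Q$ along its boxes. This gives a partition $(E_i)_i$ of $\Omega$, boxes $R_i\supset E_i$ of side $\ell_i$ and centre $x_i$, and rigid motions $b_i$ with $a=b_i$ on $E_i$. By \eqref{eq:box},
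\[
\sum_i\big(\ell_i^{d-1}+\hd(\partial^*E_i)\big)\le CH_0.
\]
Since $\partial^*(P_j\cap G_Q)\subset J_Q$, each $\partial^*E_i$ is $CM$-regular. For the same reason, the pieces contained in one set $G_Q$ satisfy $\sum_{R_i\subset S}\ell_i^{d-1}\le CM\ell(S)^{d-1}$ for every dyadic cube $S$. We number the pieces so that $\ell_i$ is nonincreasing.

\smallskip\noindent\emph{Step 2.} Let $\kappa$ be a power of two with $1/\theta\le\kappa\le2/\theta$. We translate the dyadic grid by a vector $z$, and let $D_i$ be the translated cube of side $\kappa\ell_i$ that contains $x_i$. Averaging over $z\in[0,\kappa\ell_1)^d$, we can choose $z$ so that
\begin{equation}\label{eq:bad1}
\sum_{i:\,3R_i\not\subset D_i}\hd(\partial^*E_i)\le C\theta H_0.
\end{equation}
We write $k\prec i$ if $k\le i$, $x_i\in D_k$, and $E_k,E_i$ lie in the same set $G_Q$. For fixed $k$, the corresponding boxes $R_i$ lie in at most $(\kappa+1)^d$ dyadic cubes of side $\ell_k$. By Step 1,
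\begin{equation}\label{eq:pairs}
\sum_{(k,i):\,k\prec i}\ell_i^{d-1}\le CM\kappa^dH_0.
\end{equation}

Let $n\ge4$ be an integer. For $k\prec i$ we set
\[
\delta_{ik}:=\sup_{R_i}|b_i-b_k|,\qquad Z_{ik}:=\{x\in\partial^*E_i:|b_i(x)-b_k(x)|<\delta_{ik}/n\}.
\]
If $Z_{ik}\ne\emptyset$, then $\ell_i|\nabla(b_i-b_k)|\ge c\delta_{ik}$. The two largest singular values of a skew-symmetric matrix coincide. Hence $Z_{ik}$ lies within distance $C\ell_i/n$ of a $(d-2)$-dimensional plane, and is covered by $Cn^{d-2}$ balls of radius $C\ell_i/n$. Thus $\hd(Z_{ik})\le CM\ell_i^{d-1}/n$.

The $n$ intervals $[\tau/n,2n\tau]$, with $\tau\in\{tn^3,tn^6,\dots,tn^{3n}\}$, are disjoint, and $\hd(\partial^*E_i)\le CM\ell_i^{d-1}$. By \eqref{eq:pairs} we can therefore fix $n=n(d,\theta)$, and then one of these values $\tau$, so that
\begin{equation}\label{eq:bad2}
\sum_{k\prec i}\hd(Z_{ik})+\sum_{k\prec i,\ \delta_{ik}\in[\tau/n,2n\tau]}\hd(\partial^*E_i)\le\theta H_0.
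\end{equation}

\smallskip\noindent\emph{Step 3.} Let $k(i)$ be the smallest $k\prec i$ with $\delta_{ik}\le\tau$; it exists because $i\prec i$. We set $a':=b_{k(i)}$ on $E_i$ and $P'_k:=\bigcup_{k(i)=k}E_i$. On $R_i$ we have $|b_i-b_{k(i)}|\le\tau$ and $|\nabla(b_i-b_{k(i)})|\le C\tau/\ell_i$. This gives $a-a'\in SBV(\Omega;\Rd)$ and the second estimate.

For the first one, consider $x\in\Omega\cap\partial^*E_i\cap\partial^*E_j\setminus J^t_a$ with $j<i$. Up to a null set, $|b_i(x)-b_j(x)|<t$. By Lemma~\ref{lem:regular}, \eqref{eq:bad1}, and \eqref{eq:bad2}, after removing a set of measure at most $C\theta H_0$ we may assume that:
\begin{enumerate}
\item[(i)] $E_i$ and $E_j$ lie in the same set $G_Q$, and $3R_j\subset D_j$;
\item[(ii)] $x$ belongs to none of the sets $Z_{i'k}$;
\item[(iii)] $\delta_{jk}\notin[\tau/n,2n\tau]$ for every $k\prec j$.
\end{enumerate}
Since $R_i\subset3R_j\subset D_j$, for $k\le j$ we have $k\prec i$ if and only if $k\prec j$. In particular $j\prec i$, and (ii) gives $\delta_{ij}\le nt\le\tau/n^2$. Let $k\prec j$. If $\delta_{jk}<\tau/n$, then $\delta_{ik}\le\delta_{ij}+3\delta_{jk}\le\tau$. If $\delta_{jk}>2n\tau$, then $|b_j(x)-b_k(x)|>2\tau$ by (ii), so that $\delta_{ik}>2\tau-t>\tau$. Hence $k(i)=k(j)$, and $x$ is a point of density one for $P'_{k(i)}$. The first estimate follows.
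\end{proof}

\begin{theorem}\label{thm:sharp}
Let $0<\theta<1$ and let $u$ be as in {\rm(a)} or {\rm(b)} of Theorem~\ref{thm:main}. There exist a Caccioppoli partition $(P_j)_j$ of $\Omega$ and rigid motions $a_j$ such that
\[
\hd\Big(\Omega\cap\bigcup_j\partial^*P_j\setminus J\Big)\le\theta H
\]
and $v:=u-\sum_ja_j\chi_{P_j}$ satisfies, respectively,
\begin{enumerate}
\item[(a)] $v\in BD(\Omega)$ and $|Ev|(\Omega)\le C_\theta m(\Omega)$;
\item[(b)] $v\in SBV(\Omega;\Rd)$ and $H\|v\|_{L^\infty(\Omega)}+\|\nabla v\|_{L^1(\Omega)}\le C_{\theta,p}|\Omega|^{1-1/p}\|\E u\|_{L^p(\Omega)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to obtain the first inequality with $C\theta$ in place of $\theta$.

(a) Write $u=\tilde v+a$ as in Theorem~\ref{thm:main}(a). By slicing and the area formula, for every $\xi\in\Sd$,
\[
\int_{J_a\setminus J}|[a]\cdot\xi|\,|\nu_a\cdot\xi|\dd\hd\le m(\Omega)+|E\tilde v|(\Omega).
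\]
Averaging in $\xi$ gives $\int_{J_a\setminus J}|[a]|\dd\hd\le Cm(\Omega)$. If $m(\Omega)=0$, it is enough to merge the pieces that carry the same rigid motion. Otherwise let $t:=m(\Omega)/(\theta H)$, so that $\hd(J^t_a\setminus J)\le C\theta H$. We apply Proposition~\ref{prop:small} with $H_0=CH$ and take $v:=\tilde v+a-a'$.

(b) Let $w(x):=u(x)-\sum_jA_jx\,\chi_{P_j}(x)$, with $P_j$ and $A_j$ from Theorem~\ref{thm:main}(b), and extend $w$ by zero. Then $w\in GSBD^p(\Rd)$, $\hd(J_w)\le CH$, and $\|\nabla w\|_{L^p}\le C\|\E u\|_{L^p}$.

We check that the components of $w$ are in $GSBV$. Apply Theorem~\ref{thm:CCS} in the cubes $2q$, with $q$ in a grid of side $h$. The union $\omega_h$ of the exceptional sets has perimeter at most $CH$ and volume at most $ChH$. If $\psi$ is a truncation of a component of $w$, then $\psi\chi_{\Rd\setminus\omega_h}$ is in $SBV$, with jump set contained in $\partial^*\omega_h$ and gradient bounded by $|\nabla w|$. Letting $h\to0$, we get $\psi\in SBV$ from \cite[Theorems 4.7 and 4.8]{AFP}.

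We can now use the piecewise Poincar\'e inequality \cite[Theorem 2.3]{F} in a cube containing $\Omega$. For every $\rho>0$ it provides a piecewise constant function, whose partition has interfaces of measure at most $C\rho$ outside $J_w$, and whose difference from $w$ is in $SBV$ and bounded by $C\|\nabla w\|_{L^1}/\rho$. With $\rho=H$ we obtain $u=\tilde v+a$, where $a\in PR(\Omega)$ has total perimeter at most $CH$, $\tilde v\in SBV(\Omega;\Rd)$, and
\[
\|\nabla\tilde v\|_{L^p(\Omega)}\le C\|\E u\|_{L^p(\Omega)},\qquad H\|\tilde v\|_{L^\infty(\Omega)}\le C|\Omega|^{1-1/p}\|\E u\|_{L^p(\Omega)}.
\]
If $\tilde v=0$, we merge pieces as before. Otherwise $J^t_a\subset J$ for $t:=3\|\tilde v\|_{L^\infty}$, and we conclude by Proposition~\ref{prop:small}.
\end{proof}

\section{The structure of $GBD$ functions and of their measures}\label{sec:mu}

\begin{theorem}\label{thm:structure}
Let $\Omega\subset\Rd$ be a bounded open set with $\hd(\partial\Omega)<\infty$. Then
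\[
GBD(\Omega)=BD(\Omega)+PR(\Omega),\qquad GSBD(\Omega)=SBD(\Omega)+PR(\Omega).
\]
More precisely, for every $u\in GBD(\Omega)$ and $r>0$ there is a decomposition \eqref{eq:dec} satisfying \eqref{eq:est}. Setting $\Gamma:=J^r_u\cup\bigcup_j(\Omega\cap\partial^*P_j)$, we have
\begin{equation}\label{eq:ident}
\mu_{u,r}=Ev\mres(\Omega\setminus\Gamma)+([u]\odot\nu_u)\,\hd\mres\big((\Gamma\cap J_u)\setminus J^r_u\big).
\end{equation}
In particular, $\mu^c_u=E^cv$.
\end{theorem}

\begin{proof}
Let $a=\sum_ja_j\chi_{P_j}\in PR(\Omega)$. Almost every line in a given direction contains only finitely many points of the sets $\partial^*P_j$, and the slice of $a$ is locally constant away from them. Hence $PR(\Omega)\subset GSBD(\Omega)$, which gives the inclusions $\supset$. The opposite inclusions and \eqref{eq:est} follow from Theorem~\ref{thm:main}(a) with $J=J^r_u$, from Remark~\ref{rem:control}(a), and from the equality $BD(\Omega)\cap GSBD(\Omega)=SBD(\Omega)$.

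Fix $\xi\in\Sd$. For a.e.\ $y$ the set $\Gamma^\xi_y$ is finite, and $Du^\xi_y=Dv^\xi_y$ outside it. If $B\cap\Gamma=\emptyset$, the right-hand side of \eqref{eq:mu} is therefore $Ev(B)\xi\cdot\xi$, by the slicing theorem in $BD$ \cite{ACDM}. If $B\subset\Gamma\setminus J^r_u$, only the jumps of the slices contribute, and the area formula gives $\int_{B\cap J_u}([u]\odot\nu_u)\xi\cdot\xi\dd\hd$. This proves \eqref{eq:ident}. Taking singular parts outside $\Gamma\cup J_u\cup J_v$, we obtain $\mu^c_u=E^cv$, since both measures vanish on sets that are $\sigma$-finite with respect to $\hd$.
\end{proof}

The main theorem of \cite{DMD} enters this proof only to express the bound \eqref{eq:est} in terms of $|\mu_{u,r}|$. If one uses instead the controlling measure provided by the definition of $GBD(\Omega)$, the argument shows that the right-hand side of \eqref{eq:ident} is a matrix-valued measure satisfying \eqref{eq:mu}.

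\begin{corollary}\label{cor:fine}
Let $\Omega\subset\Rd$ be a bounded open set and let $u\in GBD(\Omega)$.
\begin{enumerate}
\item[(a)] The function $u$ is approximately differentiable a.e.\ in $\Omega$.
\item[(b)] For $|\mu^c_u|$-a.e.\ $x\in\Omega$ there are $\zeta(x),\nu(x)\in\Rd$ such that $\frac{{\rm d}\mu^c_u}{{\rm d}|\mu^c_u|}(x)=\zeta(x)\odot\nu(x)$.
\item[(c)] If $\hd(\partial\Omega)<\infty$, then for every $\delta>0$ the function $u$ agrees with a function of $BD(\Omega)$ outside a set $\omega$ with $|\omega|+\hd(\partial^*\omega)<\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Properties (a) and (b) are local, so we may assume that $\Omega$ is a ball and use \eqref{eq:dec}. The function $v$ is approximately differentiable a.e.\ by \cite[Theorem 7.4]{ACDM}, and so is $u-v$ at the points of density one of the pieces. This gives (a). By \cite[Theorem 1.7]{DPR}, the polar of the singular part of $Ev$ is a symmetric tensor product almost everywhere with respect to that part. Since $\mu^c_u=E^cv$, this gives (b). For (c), take $\omega:=\bigcup_{j>n}P_j$ with $n$ large. Outside $\omega$ we have $u=v+\sum_{j\le n}a_j\chi_{P_j}$, and the right-hand side belongs to $BD(\Omega)$.
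\end{proof}

\begin{remark}
At $p=1$ the symmetric gradient cannot be replaced by the full gradient. If Theorem~\ref{thm:main}(b) held for $p=1$, testing it with smooth functions concentrated near a density point of one piece would give Korn's inequality in $L^1$, which is false \cite{Ornstein}. Nor can $BD$ be replaced by $BV$ in Theorem~\ref{thm:structure}. Lahti and Nguyen \cite{LN} construct a planar $BD$ function whose Cantor part charges a set that is negligible for the gradient of every $BV$ function, and subtracting a piecewise rigid motion does not change the Cantor part.
\end{remark}

\end{document}
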